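\documentclass{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\gl}{\mathfrak{gl}_1}
\newcommand{\Sp}{\mathsf{Spectra}}
\newcommand{\Fil}{\mathsf{FilteredRings}}
\newcommand{\Wc}[1]{W\langle #1\rangle}

\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\id}{id}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ithm}{Theorem}

\title{An Artin--Hasse sequence for the units of a commutative ring spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

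\begin{abstract}
Using the Segal conjecture for the group of order $p$ as input to an obstruction theory, we compute the connected cover of the spectrum of units of any $p$-local $\E_\infty$-ring. It is the cofiber of $V-1$ on a spectrum of Witt vectors, which is built canonically from the additive spectrum and a single stable power operation. In low degrees this gives a natural equivalence of spectra $\tau_{[n,pn-1]}\gl R\simeq\tau_{[n,pn-1]}R$ and a closed formula for $\tau_{[n,p^2n-1]}\gl R$. These extend the comparison theorems of Mathew--Stojanoska and Heard--Mathew--Stojanoska, which are used to calculate Picard groups by descent.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of units $\gl R$ of an $\E_\infty$-ring goes back to May, Quinn, and Ray~\cite{May}. It receives the obstructions to orienting Thom spectra~\cite{ABGHR}, and its suspension is the connected cover of the Picard spectrum. The covers $\tau_{\ge1}\gl R$ and $\tau_{\ge1}R$ have the same underlying space but different $k$-invariants, and a basic problem is to describe the first in terms of the second and its power operations. For graded Eilenberg--Mac\,Lane rings this was studied by Segal~\cite{Segal} and Steiner~\cite{Steiner}, and after chromatic localization the two spectra are compared by Rezk's logarithm~\cite{Rezk}.

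For a general ring, the known answers hold in a range of degrees. Mathew and Stojanoska~\cite{MS} show that the two spectra agree naturally in degrees $[n,2n-1]$. Heard, Mathew, and Stojanoska~\cite{HMS} show that when $(p-1)!$ is invertible, the differentials leaving the zero stem of the Picard descent spectral sequence behave as though the spectra agreed in degrees $[n,pn-1]$. Both papers also give a formula for the next differential leaving that stem. In this paper we work with the spectra themselves and remove the upper bound on the degree.

Write $X[a,b)$ for the part of a spectrum $X$ in degrees $a\le i<b$. If $Y=\tau_{\ge n}R$, then the Tate diagonal, the boundary map of the norm sequence, and the multiplication of $R$ compose to an operation
\[
\theta\colon \tau_{\ge n}R\longrightarrow (Y^{\otimes p})^{tC_p}\longrightarrow \Sigma (Y^{\otimes p})_{hC_p}\longrightarrow\Sigma\tau_{\ge pn}R .
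\]
The second term is $p$-complete, so $\theta$ can be multiplied by a $p$-adic integer. We prove the following.

\begin{ithm}\label{thm:main}
For each prime $p$ there is a unit $c\in\Z_p^\times$ such that, with $\vartheta=c\theta$, the following hold naturally in the $p$-local $\E_\infty$-ring $R$, for all $n\ge1$.
\begin{enumerate}
\item The operation $\vartheta$ glues $\tau_{\ge n}R,\ \tau_{\ge pn}R,\ \tau_{\ge p^2n}R,\ldots$ into a spectrum $\Wc{n}R$, and the gluing is unique in the sense of Theorem~\ref{thm:witt}. There are cofiber sequences
\begin{align*}
\Wc{pn}R&\xrightarrow{\ \ V\ \ }\Wc{n}R\longrightarrow\tau_{\ge n}R,\\
\Wc{pn}R&\xrightarrow{V-\iota}\Wc{n}R\longrightarrow\tau_{\ge n}\gl R,
\end{align*}
where $\iota$ is induced by the maps in the Whitehead tower of $R$.
\item There is an equivalence of spectra $R[n,pn)\simeq(\gl R)[n,pn)$ which is the identity on homotopy groups.
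\item Under these equivalences, the $k$-invariants $\partial^+,\partial^\times\colon R[n,pn)\to\Sigma R[pn,p^2n)$ of $R$ and of $\gl R$ satisfy
\[\partial^\times=\partial^++\bar\vartheta,\]
where $\bar\vartheta$ is induced by $\vartheta$.
\end{enumerate}
\end{ithm}

Part (1) is the counterpart for ring spectra of the presentations $\hat{\mathbb{G}}_a=\hat W/V$ and $\hat{\mathbb{G}}_m=\hat W/(V-1)$ of Cartier theory~\cite{Zink}, the second of which is given by the Artin--Hasse exponential.

The proof measures the failure of the exponential to exist. First, we filter the units of a free algebra by polynomial degree. The layers are the extended powers $D_kX$, so the obstructions to a natural exponential lie in the spectra of natural transformations $X\to D_kX$. A transfer argument shows that these vanish unless $k$ is a power of $p$, and the Segal conjecture shows that each of the others has rank at most one. Next, we show that the obstruction in degree $p$ generates its group. The square of this obstruction is zero, because it is a composite of consecutive boundary maps, and this forces the obstruction spectra in all degrees above $p$ to vanish. Finally, we use the vanishing to construct both $W$ and the Artin--Hasse map. The argument also shows that the spectrum attached to \emph{any} natural infinite loop structure on connected nonunital $\E_\infty$-rings is determined by one $p$-adic integer (Corollary~\ref{cor:rigid}).

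\subsection{Acknowledgements}

Truncated logarithms were brought to bear on units in~\cite{HMS}. The obstruction in Theorem~\ref{thm:unit} is a spectral form of the $p$th power obstruction to exponentiating an additive cocycle, found with the degree filtration by Hughes, Lau, and Peterson~\cite[Section 5]{HLP}. Spectra of stable power operations, and their relation to the Tate diagonal, are studied by Glasman and Lawson~\cite{GL}. Lemma~\ref{lem:pir} is due to Pirashvili~\cite{Pirashvili}. Part (2) of Theorem~\ref{thm:main} is closely related to Kuhn's use of Tate vanishing to split Goodwillie towers~\cite{Kuhn}. Theorem~\ref{thm:vanish} is closely related to the calculations of Adams, Gunawardena, and Miller~\cite{AGM} and Carlsson~\cite{Carlsson}, and its statement may be familiar to experts. Our proof does not use those calculations.

\section{Filtered rings and their units}

All spectra are $p$-local, $\Sph$ is the $p$-local sphere, and $\Sph_p$ is its completion. Categories are $\infty$-categories in the sense of~\cite{HA}, and functor categories are formed in a larger universe. A spectrum is $m$-connective if its homotopy vanishes below degree $m$, and connected if it is $1$-connective. We write $B/A$ for a cofiber, and $\nat(A,B)$ for the spectrum of natural transformations between two spectrum-valued functors. A \emph{connected ring} is a connected nonunital $\E_\infty$-ring.

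\begin{defn}
A \emph{delooping} is a functor $g$ from connected rings to connective spectra, together with a natural equivalence of pointed spaces $\Omega^\infty g(J)\simeq\Omega^\infty J$. We use this equivalence to identify $\pi_*g(J)$ with $\pi_*J$. The two main examples are
\[g_a(J)=J,\qquad g_m(J)=\fib\big(\gl(\Sph\oplus J)\to\gl\Sph\big),\]
the equivalence in the second case being $1+x\mapsto x$.
\end{defn}

\begin{defn}
A \emph{filtered ring} is a nonunital commutative algebra, for Day convolution, in towers of spectra
\[I=(I^1\leftarrow I^2\leftarrow I^3\leftarrow\cdots),\]
such that each $I^j$ is $j$-connective. Such an algebra is the same as an algebra over the operad whose colors are the positive integers, with one operation $(j_1,\ldots,j_k)\to j$ whenever $k\ge1$ and $j_1+\cdots+j_k\ge j$. In particular, $I$ is a tower of connected rings.

The operad map $j\mapsto pj$ defines an endofunctor $\rho$ of $\Fil$, with $(\rho I)^j=I^{pj}$. The inequalities $pj\ge j$ define a natural map $\iota\colon\rho I\to I$. For a functor $A\colon\Fil\to\Sp$ we write $A\rho$ for $A\circ\rho$, and again $\iota\colon A\rho\to A$ for the induced map. Given a delooping $g$, we set
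\[U(I)=I^1,\qquad G(I)=g(I^1),\qquad \bar G=G/G\rho .\]
Thus $U$ is the functor $G$ belonging to $g_a$.
\end{defn}

\begin{rem}\label{rem:examples}
We need two kinds of filtered rings.
\begin{enumerate}
\item The Whitehead tower is lax symmetric monoidal, so an $\E_\infty$-ring $R$, with or without unit, and an integer $n\ge1$ give a filtered ring $I^j=\tau_{\ge jn}R$. Applying $\rho$ replaces $n$ by $pn$. If $R$ is unital, the ring map $\Sph\oplus I^1\to R$ induces $g_m(I^1)\simeq\tau_{\ge n}\gl R$, as one sees on homotopy groups.
\item As a functor to connected spectra, $U$ has a left adjoint
\[\Free(X)^j=\bigoplus_{k\ge j}D_kX,\qquad D_kX=(X^{\otimes k})_{h\Sigma_k}.\]
If $X$ is $m$-connective, then $\Free(X)^j$ is $jm$-connective.
\end{enumerate}
\end{rem}

\begin{lem}\label{lem:layers}
For a connected spectrum $M$, the tower $tM=(M\leftarrow0\leftarrow0\leftarrow\cdots)$ is a filtered ring in a unique way, and there is a natural map of filtered rings $I\to t(I^1/I^2)$. For any delooping $g$ there are natural equivalences
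\[G(tM)\simeq M,\qquad g(I^k)/g(I^{k+1})\simeq I^k/I^{k+1}.\]
The first of these lifts the given equivalence of underlying spaces.
\end{lem}
\begin{proof}
The functor $I\mapsto t(I^1/I^2)$ is the localization of towers onto those which vanish above level $1$. It annihilates every tensor product of two towers, since $(I\otimes I')^2\to(I\otimes I')^1$ is an equivalence. So it is compatible with tensor products, and the local category has the zero tensor product. This proves the first sentence.

For an additive category $\mathcal C$, the functor $\Omega^\infty$ identifies product-preserving functors from $\mathcal C$ to connective spectra with product-preserving functors from $\mathcal C$ to spaces~\cite[Section 2]{GGN}. The functors $M\mapsto G(tM)$ and $M\mapsto M$ preserve finite products and have the same underlying spaces, so they are equivalent.

The map $I\to t(I^1/I^2)$ gives a fiber sequence of connected rings $I^2\to I^1\to I^1/I^2$. Applying $g$ gives a sequence of connected spectra which is a fiber sequence on underlying spaces, and hence is a cofiber sequence. This is the case $k=1$ of the last equivalence. For general $k$, apply this case to the filtered ring $j\mapsto I^{k+j-1}$.
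\end{proof}

\section{Stable operations and the Tate diagonal}

In this section all functors go from connected spectra to spectra, and $\id$ is the inclusion. A functor is reduced if it takes $0$ to $0$. We repeatedly use that an adjunction $L\dashv R$ gives $\nat(A\circ R,B)\simeq\nat(A,B\circ L)$.

\begin{defn}
Put $\Lambda F=\nat(\id,F)$ and $P_k=\Lambda D_k$. The functor $\Lambda$ is exact and preserves limits, so it commutes with homotopy fixed points and with $p$-completion. Evaluation at $\Sigma\Sph$ is an equivalence from colimit-preserving functors to spectra, so $P_1=\Sph$.
\end{defn}

\begin{lem}\label{lem:pir}
If $F$ and $F'$ are reduced, then $\Lambda(F\otimes F')=0$.
\end{lem}
\begin{proof}
Let $B(X,Y)=F(X)\otimes F'(Y)$. The diagonal functor is left adjoint to the direct sum, so
\[\Lambda(F\otimes F')\simeq\nat(\mathrm{pr}_1\oplus\mathrm{pr}_2,B).\]
The functor $X\mapsto(X,0)$ is left adjoint to $\mathrm{pr}_1$, so $\nat(\mathrm{pr}_1,B)\simeq\Lambda B(-,0)=0$. The same holds for $\mathrm{pr}_2$.
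\end{proof}

The one deep input to this paper is the following form of the Segal conjecture for $C_p$. For the sphere it is due to Lin and to Gunawardena.

\begin{thm}\label{thm:segal}
If $Y$ is bounded below, the Tate diagonal $Y\to(Y^{\otimes p})^{tC_p}$, which is natural in $Y$, exhibits its target as the $p$-completion of $Y$.
\end{thm}
\begin{proof}
This is proved by Nikolaus and Scholze~\cite[Theorem III.1.7]{NS}.
\end{proof}

\begin{defn}
Write $CY=(Y^{\otimes p})_{hC_p}$. For $a\in\Z_p$ and $Y$ bounded below, let $\delta_a$ be the natural map
\[\delta_a\colon Y\longrightarrow Y^\wedge_p\xrightarrow{\ a\ }Y^\wedge_p\simeq(Y^{\otimes p})^{tC_p}\longrightarrow\Sigma CY,\]
whose last arrow is the boundary map of the norm sequence.
\end{defn}

\begin{lem}\label{lem:C}
Let $F$ be reduced with bounded below values, and let $a$ be a unit. Then $\delta_a\colon\Lambda F\to\Sigma\Lambda(C\circ F)$ is a $p$-completion. In particular, for $r\ge1$ the iterate $C^r$ has $\Lambda C^r\simeq\Sigma^{-r}\Sph_p$, and the $r$-fold iterate of $\delta_a$ generates $\pi_{-r}\Lambda C^r\cong\Z_p$.
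\end{lem}
\begin{proof}
Apply $\Lambda$ to the norm sequence $C\circ F\to(F^{\otimes p})^{hC_p}\to(F^{\otimes p})^{tC_p}$. The middle term becomes $\Lambda(F^{\otimes p})^{hC_p}$, which is zero by Lemma~\ref{lem:pir}. The last term becomes $(\Lambda F)^\wedge_p$ by Theorem~\ref{thm:segal}. The second statement follows by induction from $\Lambda\id=\Sph$.
\end{proof}

\begin{lem}\label{lem:Pk}
The spectra $P_k$ have the following properties.
\begin{enumerate}
\item If $k$ is not a power of $p$, then $P_k=0$.
\item For $r\ge1$, either the projection $C^r\to D_{p^r}$ induces an equivalence $\Lambda C^r\simeq P_{p^r}$, or $P_{p^r}=0$.
\item If $P_{p^r}=0$, then $P_{p^{r+1}}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $H\le\Sigma_k$ has index prime to $p$. The composite of the transfer and the projection $(X^{\otimes k})_{hH}\to D_kX$ multiplies the $E^2$-page of the homotopy orbit spectral sequence by the index. It is therefore an equivalence, and the projection has a natural section.

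If $k$ is not a power of $p$, a Sylow $p$-subgroup of $\Sigma_k$ is intransitive, so we may take $H=\Sigma_i\times\Sigma_j$ with $i,j\ge1$. Then $P_k$ is a retract of $\Lambda(D_i\otimes D_j)=0$.

For (2), take $H$ to be the $r$-fold wreath power of $C_p$. Then $\Lambda C^r\to P_{p^r}$ has a section. Its source $\Sigma^{-r}\Sph_p$ is indecomposable, since its ring of self-maps up to homotopy is $\Z_p$.

For (3), take $H=\Sigma_{p^r}\wr C_p$. Then $P_{p^{r+1}}$ is a retract of $\Lambda(C\circ D_{p^r})\simeq\Sigma^{-1}(P_{p^r})^\wedge_p$.
\end{proof}

\section{The truncated exponential and its obstruction}

The spectra $P_k$ control natural maps from $U$ to $G$. We now use the multiplicative delooping to decide, for each $r$, which alternative holds in Lemma~\ref{lem:Pk}(2).

\begin{defn}
Let $k=p^r$. Since $kj\ge k+j-1$, Lemma~\ref{lem:layers} gives a natural map of filtered rings
\[\pi\colon\rho^r\Free(X)\longrightarrow t(D_kX).\]
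The \emph{leading term} of a transformation $f\colon U\to\bar G\rho^r$ is the composite
\[X\longrightarrow U(\Free X)\xrightarrow{\ f\ }\bar G(\rho^r\Free X)\xrightarrow{\ \pi\ }\bar G(tD_kX)\simeq D_kX .\]
Here $\bar G(tM)=G(tM)$ because $\rho\,tM=0$. This defines a map of spectra $\nat(U,\bar G\rho^r)\to P_{p^r}$. The leading term of a map to $G\rho^r$ is that of its projection to $\bar G\rho^r$.
\end{defn}

\begin{thm}\label{thm:tower}
For every delooping and every $r\ge0$, the spectrum $\nat(U,G\rho^r)$ is the limit of a tower whose layers are the $P_k$ with $k\ge p^r$. The leading term is an equivalence $\nat(U,\bar G\rho^r)\simeq P_{p^r}$.
\end{thm}
\begin{proof}
By adjunction, $\nat(U,A)\simeq\Lambda(A\circ\Free)$ for any $A$. Write $J=\Free(X)$. Since $g(J^k)$ is $k$-connective,
\[G(\rho^rJ)=g(J^{p^r})\simeq\lim_k\, g(J^{p^r})/g(J^k).\]
By Lemma~\ref{lem:layers}, the layers of this tower are the $D_kX$ with $k\ge p^r$. Applying $\Lambda$ gives the first claim. In the same way, $\nat(U,\bar G\rho^r)$ has a finite tower with layers $P_k$ for $p^r\le k<p^{r+1}$. All but the first vanish by Lemma~\ref{lem:Pk}(1), and the projection to the first is the leading term.
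\end{proof}

\begin{defn}
The \emph{truncated exponential} $e\colon U\to\bar G$ is the transformation whose leading term is the identity.
\end{defn}

\begin{lem}\label{lem:e}
On homotopy groups, $e$ is the projection $\pi_*U=\pi_*G\to\pi_*\bar G$. Composition with $e\rho^r$ is a map $\nat(U,U\rho^r)\to\nat(U,\bar G\rho^r)$ which preserves leading terms.
\end{lem}
\begin{proof}
By naturality along $\Free(X)\to tX$, the leading term of $e$ is its restriction to the rings $tX$. So this restriction is the identity, and naturality of $e$ along $\pi$ gives the second claim.

It suffices to check the first claim on the tautological class of $J=\Free(\Sigma^m\Sph)$, for $m\ge1$. Since $J^2$ is $2m$-connective, the map $J\to t(\Sigma^m\Sph)$ induces isomorphisms on $\pi_m$ of $U$, $G$, and $\bar G$. The claim holds for $t(\Sigma^m\Sph)$, so it holds for $J$.
\end{proof}

\begin{cor}\label{cor:trunc}
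For a $p$-local $\E_\infty$-ring $R$ and $n\ge1$, the map $e$ induces a natural equivalence
\[\bar e_n\colon R[n,pn)\longrightarrow(\gl R)[n,pn)\]
which is the identity on homotopy groups.
\end{cor}
\begin{proof}
Take $g=g_m$ and $I^j=\tau_{\ge jn}R$. Then $\bar G(I)=(\gl R)[n,pn)$, so $e$ factors uniquely through $R[n,pn)$. Now apply Lemma~\ref{lem:e}.
\end{proof}

\begin{defn}
For $a\in\Z_p$, let $\theta_a\colon U\to\Sigma U\rho$ be the composite of $\delta_a\colon I^1\to\Sigma CI^1$ with the multiplication $\Sigma CI^1\to\Sigma I^p$. On a Whitehead tower this is the operation $a\theta$ of the introduction. Its leading term is the image of $\delta_a$ in $\pi_{-1}P_p$.
\end{defn}

Let $\partial\colon\bar G\to\Sigma\bar G\rho$ be the boundary map of the cofiber sequence $\bar G\rho\to G/G\rho^2\to\bar G$. The composite $\partial e$ is the obstruction to lifting $e$ to $G/G\rho^2$. We omit suspensions from the names of maps.

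\begin{thm}\label{thm:unit}
We have $P_p\simeq\Sigma^{-1}\Sph_p$. For every delooping $g$ there is a unique $c(g)\in\Z_p$ with
\begin{equation}\label{eq:obs}
\partial\circ e\simeq(e\rho)\circ\theta_{c(g)}.
\end{equation}
Moreover $c(g_a)=0$, and $c(g_m)$ is a unit.
\end{thm}
\begin{proof}
We first show that for $g_m$ the class $\partial e\in\pi_{-1}\nat(U,\bar G\rho)\cong\pi_{-1}P_p$ is not divisible by $p$. Let $R=\F_p[u]/u^{p+1}$, with $|u|=2$. This is a commutative differential graded algebra with zero differential, and hence an $\E_\infty$-algebra over $H\F_p$. Take $I^j=\tau_{\ge2j}R$. Then $G(\rho^2I)=0$ and $\bar G(\rho I)=\Sigma^{2p}H\F_p$.

If $\partial e$ were divisible by $p$, its value on $I$ would be null, and $e$ would lift to a map $\tau_{\ge2}R\to\gl R$ which is the identity on $\pi_2$. Precompose with the map $\Sigma^2H\Z\to\tau_{\ge2}R$ classifying $u$. By the adjunction between $\Sigma^\infty_+\Omega^\infty$ and $\gl$~\cite{ABGHR}, we get a ring map $\Sigma^\infty_+\CP^\infty\to R$. Extending scalars to $H\F_p$ gives a map of graded rings
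\[H_*(\CP^\infty;\F_p)\longrightarrow\F_p[u]/u^{p+1}\]
which takes a generator $\beta_1$ of $H_2$ to $u$. The source is a divided power algebra, so $\beta_1^p=p!\,\beta_p=0$. But $u^p\ne0$, a contradiction.

In particular $P_p\ne0$, so $P_p\simeq\Lambda C\simeq\Sigma^{-1}\Sph_p$ by Lemma~\ref{lem:Pk}(2). By Theorem~\ref{thm:tower} and Lemma~\ref{lem:e}, the assignment $a\mapsto(e\rho)\theta_a$ is then an isomorphism $\Z_p\to\pi_{-1}\nat(U,\bar G\rho)$ for every delooping. This defines $c(g)$, and we have shown that $c(g_m)\notin p\Z_p$. For $g_a$, the map $e$ is the projection $U\to U/U\rho$, so $\partial e=0$.
\end{proof}

\begin{thm}\label{thm:vanish}
The spectrum $P_k$ is zero unless $k=1$ or $k=p$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:Pk} it suffices to treat $k=p^2$. Take $g=g_m$ and $c=c(g_m)$. The maps $\partial$ and $\partial\rho$ are consecutive boundary maps for the filtration of $G$ by the $G\rho^r$, so their composite is null. Using \eqref{eq:obs} twice,
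\[0\simeq(\partial\rho)\,\partial\, e\simeq(\partial\rho)(e\rho)\,\theta_c\simeq(e\rho^2)(\theta_c\rho)\,\theta_c .\]
By Lemma~\ref{lem:e}, the leading term of $(\theta_c\rho)\theta_c$ is therefore zero in $\pi_{-2}P_{p^2}$.

By naturality of $\delta_c$ along the maps $X\to\Free(X)^1$ and $CX\to\Free(X)^p$, this leading term is
\[X\xrightarrow{\ \delta_c\ }\Sigma CX\xrightarrow{\ \delta_c\ }\Sigma^2C^2X\longrightarrow\Sigma^2D_{p^2}X .\]
Since $c$ is a unit, the first two maps compose to a generator of $\pi_{-2}\Lambda C^2\cong\Z_p$, by Lemma~\ref{lem:C}. So $\Lambda C^2\to P_{p^2}$ is not an equivalence, and Lemma~\ref{lem:Pk}(2) gives $P_{p^2}=0$.
\end{proof}

\begin{cor}\label{cor:vanish}
For every delooping, $\nat(U,G\rho^r)=0$ when $r\ge2$. Both of the maps
\[\nat(U,U\rho)\xrightarrow{\ e\rho\ }\nat(U,\bar G\rho)\longleftarrow\nat(U,G\rho)\]
are equivalences.
\end{cor}
\begin{proof}
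The first claim combines Theorems~\ref{thm:tower} and~\ref{thm:vanish}. It applies to $g_a$ as well as to $g$. So the leading term identifies all three displayed spectra with $P_p$, compatibly by Lemma~\ref{lem:e}.
\end{proof}

\section{Witt vectors}

The maps $U\to\Sigma U\rho\to\Sigma^2U\rho^2\to\cdots$ given by $\theta_a$ form a complex. Corollary~\ref{cor:vanish} implies that this complex can be totalized in exactly one way. The construction involves only the additive functor $U$.

\begin{defn}
A \emph{Witt functor of type} $a\in\Z_p$ is a functor $W\colon\Fil\to\Sp$ together with a cofiber sequence
\[W\rho\xrightarrow{\ V\ }W\xrightarrow{\ w\ }U\]
such that
\begin{enumerate}
\item the boundary map $U\to\Sigma W\rho$, followed by $w\rho$, is homotopic to $\theta_a$;
\item the tower $\cdots\to W\rho^2\xrightarrow{V\rho}W\rho\xrightarrow{V}W$ has limit zero.
\end{enumerate}
A map of functors $A\to U$ with fiber $K$ is \emph{admissible} if $\nat(U,K\rho^r)=0$ for all $r\ge1$.
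\end{defn}

If $A\to U$ is admissible, then by Corollary~\ref{cor:vanish}
\begin{equation}\label{eq:adm}
\nat(U,A\rho)\simeq\nat(U,U\rho),\qquad \nat(U,A\rho^r)=0\quad\text{for }r\ge2 .
\end{equation}
Admissible objects over $U$ are closed under limits of towers.

\begin{thm}\label{thm:witt}
For each $a\in\Z_p$ there is a Witt functor of type $a$. It is unique up to an equivalence compatible with $V$ and $w$.
\end{thm}
\begin{proof}
Let $A\to U$ be admissible. By \eqref{eq:adm}, the space of lifts of $\theta_a$ to a map $U\to\Sigma A\rho$ is contractible. So the category of admissible objects equipped with a lift is equivalent to the category of admissible objects, and we get a functor
\[\Phi(A)=\fib(U\to\Sigma A\rho).\]
The map $\Phi(A)\to U$ has fiber $A\rho$, so it is admissible by \eqref{eq:adm}. Thus $\Phi$ is an endofunctor of the category of admissible objects. It preserves limits of towers, and it takes a map with fiber $K$ to a map with fiber $K\rho$.

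The identity of $U$ is the terminal admissible object. Put
\[W=\lim\big(U\leftarrow\Phi U\leftarrow\Phi^2U\leftarrow\cdots\big).\]
Then $W\simeq\Phi W$, which gives a cofiber sequence satisfying (1). The fiber of $W\to\Phi^rU$ is $W\rho^{r+1}$, and the maps between these fibers are given by $V$. So (2) holds.

Now let $W'$ be any Witt functor of type $a$. By (2), each $W'\rho^r$ is the limit of a tower with layers $U\rho^s$, $s\ge r$. So $W'\to U$ is admissible by Corollary~\ref{cor:vanish}, and (1) gives an equivalence $W'\simeq\Phi W'$ respecting the cofiber sequences. Applying $\Phi$ repeatedly to $W'\to U$ gives compatible maps $W'\to\Phi^rU$. Their limit $W'\to W$ commutes with the equivalences $W'\simeq\Phi W'$ and $W\simeq\Phi W$. Its fiber is $\lim_rW'\rho^{r+1}=0$.
\end{proof}

\begin{lem}\label{lem:teich}
Let $W$ be a Witt functor. Its values are connected. For $m\ge1$, the map $w$ has a natural additive section $x\mapsto[x]$ on $\pi_m$, and
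\[\bigoplus_{k\ge0}\pi_mI^{p^k}\longrightarrow\pi_mW(I),\qquad(x_0,x_1,\ldots)\longmapsto\sum_kV^k[x_k]\]
is an isomorphism.
\end{lem}
\begin{proof}
The spectrum $W(I)$ is the limit of a tower whose layers $I^{p^k}$ have connectivity tending to infinity. So each homotopy group of the tower is eventually constant, and $W(I)$ is $d$-connective whenever every $I^j$ is.

If $X$ is a sum of copies of $\Sigma^m\Sph$, then $W(\rho\Free X)$ is $pm$-connective, so $w$ is an isomorphism on $\pi_m$ for the ring $\Free(X)$. Taking one copy, we lift the tautological class and define $[x]$ by naturality. Taking two copies shows that $[x+y]=[x]+[y]$. Hence $\pi_mW(I)=[\pi_mI^1]\oplus V\pi_mW(\rho I)$, with $V$ injective. We iterate this, noting that $\pi_mW(\rho^kI)=0$ once $p^k>m$.
\end{proof}

\section{The Artin--Hasse sequence and the calculation of $\gl R$}

\begin{thm}\label{thm:AH}
Let $g$ be a delooping and let $W$ be the Witt functor of type $c(g)$. There is a cofiber sequence of functors
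\[W\rho\xrightarrow{\ V-\iota\ }W\xrightarrow{\ E\ }G,\]
and the projection of $E$ to $\bar G$ is $e\circ w$.
\end{thm}
\begin{proof}
We repeat the construction of $W$, this time carrying along a map to $G$. Let $N=U\times_{\bar G}G$ be the pullback along $e$. There is a cofiber sequence
\[G\rho\longrightarrow N\longrightarrow U\xrightarrow{\ \beta\ }\Sigma G\rho .\]
The composite $G\rho\to N\to G$ is $\iota$, and $\beta$ projects to $\partial e$. The map $N\to U$ is admissible by Corollary~\ref{cor:vanish}.

Consider the objects $A\to N$ for which $A\to U$ is admissible. Each gives a commutative square
\[
\begin{CD}
\nat(U,A\rho) @>>> \nat(U,G\rho)\\
@VVV @VVV\\
\nat(U,U\rho) @>{e\rho}>> \nat(U,\bar G\rho).
\end{CD}
\]
Three of these maps are equivalences by \eqref{eq:adm} and Corollary~\ref{cor:vanish}, so the top one is too. Hence $\beta$ has a contractible space of lifts $U\to\Sigma A\rho$. Let $\Psi(A)$ be the fiber of the lift. It maps to $\fib(\beta)=N$, and it is admissible over $U$ by \eqref{eq:adm}.

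As before, $\Psi$ is an endofunctor which preserves limits of towers, and $N$ is terminal. So $W'=\lim_r\Psi^rN$ satisfies $W'\simeq\Psi W'$ over $N$. Write $E$ for the composite $W'\to N\to G$. The equivalence $W'\simeq\Psi W'$ gives a map of cofiber sequences
\[
\begin{CD}
W'\rho @>{V}>> W' @>{w}>> U\\
@V{E\rho}VV @VVV @|\\
G\rho @>>> N @>>> U.
\end{CD}
\]

We check that $W'$ is a Witt functor of type $c(g)$. Its boundary map induces a map $U\to\Sigma U\rho$ whose composite with $e\rho$ is $\partial e$. By \eqref{eq:obs} and Corollary~\ref{cor:vanish}, this map is $\theta_{c(g)}$. The functor $(\Psi^rN)\rho^s$ is a finite extension of functors $U\rho^k$ and $G\rho^k$ with $k\ge s$, so its values are $p^s$-connective. Hence those of $W'\rho^s$ are $(p^s-1)$-connective, and $\lim_sW'\rho^s=0$. By Theorem~\ref{thm:witt} we may identify $W'$ with $W$.

The diagram and the naturality of $E$ give homotopies
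\begin{equation}\label{eq:EV}
E\circ V\simeq\iota\circ E\rho\simeq E\circ\iota .
\end{equation}
So $E$ factors through the cofiber of $V-\iota$. It remains to show that
\begin{equation}\label{eq:ses}
0\longrightarrow\pi_mW(\rho I)\xrightarrow{\ V-\iota\ }\pi_mW(I)\xrightarrow{\ E\ }\pi_mG(I)\longrightarrow0
\end{equation}
is exact for all $I$ and all $m\ge1$.

For the ring $\Free(\Sigma^m\Sph)$, the projection $G\to\bar G$ is an isomorphism on $\pi_m$. Since $E$ projects to $ew$, Lemma~\ref{lem:e} gives $E[x]=x$ for the tautological class, and hence for every $x$. In the coordinates of Lemma~\ref{lem:teich}, with $x_k\in\pi_mI^{p^k}$, the relation \eqref{eq:EV} and the naturality of $V$ and $[-]$ now give
\begin{align*}
E(x_0,x_1,x_2,\ldots)&=x_0+\iota x_1+\iota^2x_2+\cdots,\\
(V-\iota)(x_1,x_2,\ldots)&=(-\iota x_1,\ x_1-\iota x_2,\ x_2-\iota x_3,\ \ldots).
\end{align*}
All of these sequences are finitely supported. Looking at the last nonzero coordinate shows that $V-\iota$ is injective, and that every sequence is congruent modulo its image to one of the form $(x_0,0,0,\ldots)$. Since $E$ maps such sequences isomorphically onto $\pi_mG(I)$, the sequence \eqref{eq:ses} is exact.
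\end{proof}

\begin{cor}\label{cor:rigid}
Two deloopings $g$ and $g'$ are equivalent as functors to spectra if and only if $c(g)=c(g')$.
\end{cor}
\begin{proof}
If $c(g)=c(g')$, then $G\simeq G'$ by Theorems~\ref{thm:witt} and~\ref{thm:AH}. Evaluating on the filtered ring $(\tau_{\ge j}J)_j$ gives $g(J)\simeq g'(J)$, naturally in $J$. Conversely, an equivalence $g\simeq g'$ acts on $G(tM)\simeq M\simeq G'(tM)$ by a unit $\lambda\in\pi_0P_1=\Z_{(p)}$. It therefore carries $e$ to $\lambda e'$, and $\lambda$ cancels from the two sides of \eqref{eq:obs}.
\end{proof}

From now on $g=g_m$, $c=c(g_m)$, and $\vartheta=\theta_c$, and $W$ is the Witt functor of type $c$. Given a $p$-local $\E_\infty$-ring $R$ and $n\ge1$, we take $I^j=\tau_{\ge jn}R$ and define $\Wc{n}R=W(I)$. The naturality square of $\vartheta$ for $\iota\colon\rho I\to I$ induces on cofibers a map
\[\bar\vartheta\colon R[n,pn)\longrightarrow\Sigma R[pn,p^2n).\]

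\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorems~\ref{thm:witt} and~\ref{thm:AH} together with Remark~\ref{rem:examples}(1). Part (2) is Corollary~\ref{cor:trunc}.

For (3), put $A_0=R[n,pn)$ and $A_1=R[pn,p^2n)$. By Lemma~\ref{lem:teich}, the map $w$ identifies $W(I)[n,pn)$ with $A_0$ and $W(\rho I)[pn,p^2n)$ with $A_1$. By the same lemma,
\[(\iota,V)\colon A_1\oplus A_1\longrightarrow W(I)[pn,p^2n)\]
is an equivalence. Let $(\kappa_1,\kappa_2)\colon A_0\to\Sigma A_1\oplus\Sigma A_1$ be the resulting $k$-invariant of $W(I)$. We apply the naturality of $k$-invariants to three maps out of $W(I)$.

The map $w$ is the identity on $A_0$ and the first projection on $A_1\oplus A_1$. So $\kappa_1=\partial^+$.

Next, let $W_2=\fib(\vartheta)$, and let $B$ be the cofiber of $\iota\colon W_2(\rho I)\to W_2(I)$. This is an extension of $A_0$ by $A_1$ with $k$-invariant $\bar\vartheta$. The map $W(I)\to W_2(I)\to B$ is the identity on $A_0$ and the second projection on $A_1\oplus A_1$. So $\kappa_2=\bar\vartheta$.

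Finally, $E$ induces $\bar e_n$ on $A_0$, and by \eqref{eq:EV} it induces $\bar e_{pn}$ on each copy of $A_1$. So
\[\partial^\times\circ\bar e_n\simeq\bar e_{pn}\circ(\kappa_1+\kappa_2)\simeq\bar e_{pn}\circ(\partial^++\bar\vartheta).\]
Every map and homotopy used here is natural in $R$.
\end{proof}

\begin{cor}\label{cor:Hinfty}
Up to equivalence, $(\gl R)[n,p^2n)$ depends only on the spectrum $R$ and the homotopy class of the multiplication $CR\to R$. In particular, it depends only on the underlying $H_\infty$-ring.
\end{cor}
\begin{proof}
Put $Z=CI^1/CI^p$. By its definition, $\bar\vartheta$ is a composite $A_0\to\Sigma Z\to\Sigma A_1$. The first map is induced by $\delta_c$, and so depends only on the spectrum $R$. Since $CI^p$ is $p^2n$-connective, the map $Z\to A_1$ is determined by its restriction to $CI^1$. This restriction comes from the unique lift of $CI^1\to CR\to R$ to $\tau_{\ge pn}R$.
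\end{proof}

\begin{defn}
Put $M=\Sigma^nH\pi_nR$. The spectrum $CM$ is $pn$-connective, and multiplication in $\pi_*R$ defines a homomorphism $\pi_{pn}CM\to\pi_{pn}R$. Let $\mathcal P$ be the stable cohomology operation
\[\mathcal P\colon\Sigma^nH\pi_nR\xrightarrow{\ \delta_c\ }\Sigma CM\longrightarrow\Sigma^{pn+1}H\pi_{pn}R .\]
It is natural in the graded ring $\pi_*R$.
\end{defn}

\begin{cor}\label{cor:descent}
Let $R_\bullet$ be a small diagram of $p$-local $\E_\infty$-rings, let $n\ge1$, and put $r=(p-1)n+1$. The Postnikov towers give spectral sequences for $\lim\tau_{\ge n}R_\bullet$ and $\lim\tau_{\ge n}\gl R_\bullet$ with the common page $E_2^{s,t}=\lim^s\pi_tR_\bullet$, $t\ge n$. For every $s$, the differentials $d_2,\ldots,d_{r-1}$ leaving bidegree $(s,n)$ agree. If $x$ survives them, then
\[d_r^\times x=d_r^+x+\mathcal Px\]
modulo the images of shorter differentials.
\end{cor}
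\begin{proof}
The differentials of length less than $r$ leaving row $n$ are determined by the truncation to $[n,pn)$, so they agree by Corollary~\ref{cor:trunc}. The images of the shorter differentials in row $pn$ agree by the same corollary applied to $n+1$.

To compute $d_rx$, one lifts $x$ to $\lim R_\bullet[n,pn)$, applies the $k$-invariant, and projects to $\lim\Sigma^{pn+1}H\pi_{pn}R_\bullet$. By Theorem~\ref{thm:main}(3), it suffices to show that this projection of $\bar\vartheta$ is naturally the composite of $A_0\to M$ with $\mathcal P$. With $Z$ as in the previous proof, the map $I^1\to M$ induces a map $Z\to CM$ of $pn$-connective spectra which is an isomorphism on $\pi_{pn}$. So $Z\to A_1\to\Sigma^{pn}H\pi_{pn}R$ factors uniquely through $CM$, by the multiplication map. The naturality of $\delta_c$ finishes the proof.
\end{proof}

\section{Outro}

We end by placing these results next to the earlier ones and recording what they leave undone.

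\begin{rem}
The range in Theorem~\ref{thm:main}(2) cannot be enlarged in general. For $R=\F_p[u]/u^{p+1}$, the proof of Theorem~\ref{thm:unit} shows that there is no equivalence $\tau_{[2,2p]}R\simeq\tau_{[2,2p]}\gl R$, natural or not.

On the other hand, that part of the theorem needs only that $(p-1)!$ be invertible in $\pi_0R$, which is the hypothesis of~\cite{HMS}. Over $\Z[1/(p-1)!]$ the functor $D_k$ is a retract of $X\mapsto X^{\otimes k}$ for $1<k<p$, so $P_k=0$ for these $k$. No other vanishing is used in constructing $e$ or in proving Corollary~\ref{cor:trunc}.
\end{rem}

\begin{rem}
Since $\Sigma\gl R$ is the connected cover of the Picard spectrum, the multiplicative spectral sequence of Corollary~\ref{cor:descent} maps to the Picard descent spectral sequence. The zero stem of the latter corresponds to $s=n+1$, and there our range of agreement is the one found in~\cite{HMS}. The corollary treats all $s$ at once. Theorem~\ref{thm:main}(3) also governs the longer differentials, as far as row $p^2n-1$. Beyond that, Theorem~\ref{thm:main}(1) gives a fiber sequence
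\[\lim\Wc{pn}R_\bullet\xrightarrow{\ V-\iota\ }\lim\Wc{n}R_\bullet\longrightarrow\lim\tau_{\ge n}\gl R_\bullet\]
with no restriction on degrees.
\end{rem}

\begin{rem}
The uniqueness in Theorem~\ref{thm:witt} concerns functors. For one particular ring, the nullhomotopy of $\vartheta^2$ and its higher analogues are supplied by the $\E_\infty$-structure, so we make no claim that Corollary~\ref{cor:Hinfty} persists beyond degree $p^2n-1$. The unit $c$ is specified uniquely by \eqref{eq:obs}, but we have not evaluated it numerically. Finally, our filtrations converge because the rings are connected. The gluing of $(\pi_0R)^\times$ onto $\tau_{\ge1}\gl R$ is therefore not addressed here.
\end{rem}

\end{document}
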